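\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=magenta]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\gain}{\mathsf{gain}}
\newcommand{\Round}{\mathsf{Round}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\title{Matching Augmentation Below $3/2$ via Rooted Local Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The matching augmentation problem (MAP) asks for the fewest edges that complete a given matching to a $2$-edge-connected spanning subgraph. We give a deterministic polynomial-time algorithm with approximation ratio $1.4999$, where the best established ratio was $13/8=1.625$. The main step is a $(3/2+\eps)$-approximation for the minimum-weight $2$-edge-connected spanning subgraph problem with weights in $\{0\}\cup[1,W]$, for any fixed $W$. This includes forest augmentation, for which the established ratios were above $1.99$. The algorithm is a local search that may join any vertex to a root at a large constant price. A decomposition lemma shows that moves of constant size suffice, and splitting along light cuts removes the artificial edges at a small loss. For MAP, a second algorithm based on path covers takes the ratio below $3/2$.
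\end{abstract}

\section{Introduction}

An instance of the \texttt{Matching Augmentation Problem (MAP)} is an undirected graph $G$ with edge weights $0$ and $1$ in which no two edges of weight $0$ share a vertex. The goal is a lightest $2$-edge-connected spanning subgraph ($2$-ECSS), that is, a lightest edge set that keeps all vertices connected when any one edge fails. Allowing an arbitrary set of weight-$0$ edges gives the \texttt{Forest Augmentation Problem (FAP)}.

A ratio of $2$ is classical, even for arbitrary weights~\cite{KV94,Jain01}. For \texttt{MAP} it was lowered to $7/4$~\cite{CDGKN20}, then to $5/3$~\cite{CCDZ21}, and then to $13/8$ by Garg, Hommelsheim and Megow~\cite{GHM23}. These three algorithms start from a minimum $2$-edge-cover. A second line of work, begun by Bamas, Drygala and Svensson~\cite{BDS22}, compares the output with the Cut LP. Its latest result is the ratio $59/33$ of Alimi and M\"omke~\cite{AM26}, who list $13/8$ as the best established guarantee against the optimum.

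\medskip\noindent\textbf{Our results.}
We show that \texttt{MAP} can be approximated within a factor strictly smaller than $3/2$.

\begin{theorem}\label{thm:map}
\texttt{MAP} admits a deterministic polynomial-time algorithm with approximation ratio $1.4999$.
\end{theorem}

Most of the improvement comes from an algorithm that does not use the matching structure.

\begin{theorem}\label{thm:bounded}
Fix $W\ge1$ and $\eps>0$. The minimum-weight $2$-ECSS problem with weights in $\{0\}\cup[1,W]$ admits a deterministic polynomial-time algorithm with approximation ratio $\frac32+\eps$. In particular, so does \texttt{FAP}.
\end{theorem}

Both guarantees are relative to the integral optimum and do not bound the integrality gap of the Cut LP. The exponents in the running times are large constants. We have not optimized the last digits of $1.4999$.

\medskip\noindent\textbf{Further related work.}
Grandoni, Jabal Ameli and Traub~\cite{GJT22} gave the first ratio below $2$ for \texttt{FAP}, namely $1.9973$. The preprint version of~\cite{Hom25} gives $1.9955$, and its conference version gives $1.9412$ when the weight-$0$ edges form paths of bounded length. A ratio of $3/2$ for \texttt{FAP} has been claimed in a preprint of \c{C}ivril~\cite{Civ24}. We have not verified that claim and do not use it, and Theorem~\ref{thm:map} goes below it for \texttt{MAP}.

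For weights in $[1,W]$, Hommelsheim and Kollenberg~\cite{HK26} recently obtained the ratio $2-\frac1{5W+3}$. Theorem~\ref{thm:bounded} improves this for every fixed $W$. Their result, unlike ours, is relative to the Cut LP and runs in polynomial time when $W$ is part of the input.

Smaller ratios are known in two special cases. If all weights are $1$, the ratio $5/4$ is achievable~\cite{BGG25}, and recent preprints go slightly lower (see~\cite{HK26}). If the weight-$0$ edges form a spanning tree, the problem is tree augmentation. There the ratio $1.393$ is known for unit weights~\cite{CTZ21}, with $4/3$ announced in~\cite{Kor26}, and $1.49$ is known for arbitrary weights~\cite{CDKS26}. For the related problem of finding a smallest strongly connected spanning subgraph, the ratio $3/2$ was beaten only very recently~\cite{HY26}.

\medskip\noindent\textbf{Organization of the rest of the paper.}
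Section~\ref{sec:overview} fixes notation and explains the ideas. Section~\ref{sec:local} describes the local search, and Section~\ref{sec:remove} turns its output into a feasible solution. Section~\ref{sec:spread} gives the second algorithm for \texttt{MAP}. Section~\ref{sec:proofs} proves Theorems~\ref{thm:map} and~\ref{thm:bounded}, and Section~\ref{sec:conclusion} discusses what remains open. Lemmas that are stated without proof in these sections are proved in Appendices~\ref{app:local}--\ref{app:spread}.

\section{Technical overview}\label{sec:overview}

\subsection{Preliminaries}

Graphs may have parallel edges but no loops. A single vertex counts as $2$-edge-connected. The input $G=(V,E)$ is $2$-edge-connected, has $n\ge2$ vertices, and has rational weights $c\ge0$. An edge is a \emph{zero-edge} if its weight is $0$, and is \emph{paid} otherwise. In \texttt{MAP} the paid edges are also called \emph{unit-edges}.

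We identify subgraphs with their edge sets, write $a(X)=\sum_{i\in X}a_i$ for a vector $a$ and an index set $X$, and put $c(x)=\sum_e c_ex_e$ for $x\in\mathbb{R}^E$. The least weight of a $2$-ECSS is $\opt$. For $S\subseteq V$, we write $\bar S$ for the complement, $\delta(S)$ for the set of edges with exactly one end in $S$, and $G/S$ for the graph obtained by contracting $S$ and deleting loops. The feasible region of the \emph{Cut LP} is
\[
\LP(G)=\{x\in[0,1]^E:\ x(\delta(S))\ge2\ \text{ for all }\emptyset\ne S\subsetneq V\}.
\]

We use five published results. The first two follow; Facts~\ref{fact:cycles}--\ref{fact:frank} are stated where they are needed.

\begin{fact}[Jain~\cite{Jain01}]\label{fact:jain}
For any nonnegative weights $d$, a $2$-ECSS of weight at most $2\min\{d(y):y\in\LP(G)\}$ can be found in polynomial time.
\end{fact}

\begin{fact}[ellipsoid method {\cite[Chapter~6]{GLS88}}]\label{fact:ellipsoid}
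Suppose that a polynomial-time procedure answers every query $x\in\mathbb{Q}^E$ with a linear inequality that $x$ violates. Suppose also that the encoding length of the answer is bounded by a polynomial in the size of the instance, independently of $x$. Then one can find, in polynomial time, a sequence of queries whose answers have no common solution.
\end{fact}

\subsection{The previous template and the directed relaxation}

The $13/8$-approximation~\cite{GHM23} excludes a list of small configurations, computes a minimum $2$-edge-cover, and pays for covering its bridges and gluing its components with credits. Short cycles in the cover hold too little credit, and they limit the ratio.

We start instead from the directed relaxation of Khuller and Vishkin~\cite{KV94}. Fix a root, replace each edge by two opposite arcs, and ask for two arcs entering every nonempty vertex set that avoids the root. This loses a factor of $2$, because both arcs of an edge may be needed. For tree augmentation, Traub and Zenklusen~\cite{TZ22} reduce a similar loss to $3/2+\eps$ by a local search whose potential counts a doubly used edge $3/2$ times. We use their potential. Directed solutions were first improved by tree augmentation techniques in the setting of \texttt{FAP} in~\cite{GJT22}.

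\subsection{Highlights of our approach}

\paragraph*{Virtual edges.}
Let $P$ be a $2$-edge-connected subgraph through the root. If we insert both arcs of each edge of $P$, we may delete all other arcs whose head lies in $P$. However, an optimal solution such as a Hamiltonian cycle need not contain any small $P$ of this kind. We therefore allow every vertex to be joined to the root at a large constant price $C$. A segment of the cycle that is much longer than $C$ can then be inserted at a small relative overhead.

\paragraph*{Small improving moves.}
Our key lemma finds such a move inside every $2$-edge-connected graph. We contract small subgraphs that pay for themselves for as long as possible. A uniform cycle cover of the contracted graph then contains a long cycle that pays for itself, and a segment of that cycle is the move.

\paragraph*{Splitting at light cuts.}
The local optimum uses few virtual edges, but deleting them can leave many bridges. We repair these with the help of a point $x\in\LP(G)$. Cuts of large $x$-value are cheap to cover, and so are cuts with a small side. If any other cut is uncovered, we split the instance along it and start again on both parts. This treatment of heavy and light cuts adapts an idea of Adjiashvili~\cite{Adj19} for tree augmentation. As is common in that area (see~\cite{CTZ21}), we either round $x$ or cut it off.

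\paragraph*{Going below $3/2$.}
When the potential is tuned to $x$, the local search saves a further $\frac14\sum_e c_ex_e^2$. Large LP values are also the source of the saving in~\cite{BDS22}. If this sum is tiny for a \texttt{MAP} instance, then most vertices have many neighbors. In that case a good path cover can be completed with little more than one edge per path end, which gives a ratio close to $4/3$. Packing paths was used for related problems in~\cite{GJT22,Hom25}.

\subsection{Important definitions}

\begin{definition}[rooted extension, piece]
Fix a root $r\in V$ and a constant $C\ge1$. The \textbf{rooted extension} $G^+$ arises from $G$ by adding, for each $v\ne r$, two parallel \textbf{virtual} edges $rv$ of weight $C$. A \textbf{piece} is a $2$-edge-connected subgraph of $G^+$ that contains $r$. It need not be spanning.
\end{definition}

\begin{definition}[separating inequality]
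A linear inequality is \textbf{valid} for $G$ if the incidence vector of every $2$-ECSS of $G$ satisfies it. It \textbf{separates} $x$ if it is valid and $x$ violates it.
\end{definition}

Let $G'$ arise from $G$ by contractions, and regard its edges as edges of $G$. Points of $\LP(G)$ restrict to points of $\LP(G')$, and a $2$-ECSS of $G$ restricts to a $2$-ECSS of $G'$. Hence an inequality that is valid for $G'$ is valid for $G$.

Throughout, $\eta\le\frac1{12}$ is a constant such that $1/\eta$ is a positive integer.

\subsection{Algorithm overview}

\begin{itemize}
\item[Step 1:] Given $x\in\LP(G)$, run the local search in $G^+$. It either separates $x$ or finds a light $2$-ECSS of $G^+$ (Section~\ref{sec:local}).
\item[Step 2:] Delete the virtual edges. Then either repair the solution, or split the instance and return to Step~1 for both parts (Section~\ref{subsec:round}).
\item[Step 3:] Let the ellipsoid method choose the points $x$ for Steps~1 and~2 (Section~\ref{subsec:ellipsoid}).
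\item[Step 4:] For \texttt{MAP}, also compute and complete a path cover (Section~\ref{sec:spread}), and output the lighter of the two solutions.
\end{itemize}

\section{Local search in the rooted extension}\label{sec:local}

In this section the weights lie in $\{0\}\cup[1,\infty)$, we have $\opt>0$, and a point $x\in\LP(G)$ is given. Put $\beta_e=\frac12$ for virtual edges and $\beta_e=\frac12-\eta\lfloor x_e/(4\eta)\rfloor$ for $e\in E$. Then
\begin{equation}\label{eq:beta}
\tfrac14\le\beta_e\le\tfrac12
\qquad\text{and}\qquad
\tfrac12-\tfrac{x_e}4\le\beta_e\le\tfrac12-\tfrac{x_e}4+\eta
\qquad(e\in E).
\end{equation}

\begin{definition}[directed solution, potential]
Replace each edge of $G^+$ by two opposite arcs. A set $A$ of these arcs is a \textbf{directed solution} if at least two arcs of $A$ enter every nonempty $S\subseteq V\setminus\{r\}$. An edge is \textbf{single} or \textbf{double} if $A$ contains one or both of its arcs, respectively. The \textbf{potential} of $A$ is
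\[
\Phi(A)=\sum_{e\text{ single}}c_e+\sum_{e\text{ double}}(1+\beta_e)c_e .
\]
\end{definition}

Two arcs that enter the same set come from different edges. So the single and double edges form a $2$-ECSS $H(A)$ of $G^+$.

Fix a directed solution $A$. The \emph{share} of an arc of $A$ is $c_e$ if its edge $e$ is single, and $\beta_ec_e$ if $e$ is double. Let $p(v)$ be the total share of the arcs of $A$ with head $v$. Then
\begin{equation}\label{eq:cost}
c(H(A))=p(V)+\sum_{e\text{ double}}(1-2\beta_e)c_e .
\end{equation}
Put $u_e=2\beta_ec_e$ if $e$ is double, and $u_e=(1+\beta_e)c_e$ for all other edges of $G^+$. For a piece $P$, define
\[
\gain(P)=p(V(P))-u(P).
\]
Let $A_P$ arise from $A$ by deleting all arcs with head in $V(P)$ and then adding both arcs of every edge of $P$.

\begin{lemma}\label{lem:exchange}
For every piece $P$, the set $A_P$ is a directed solution and $\Phi(A_P)\le\Phi(A)-\gain(P)$.
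\end{lemma}

The next lemma is the heart of the paper. Let $L=\lceil 3C/\eta\rceil+1$.

\begin{lemma}[decomposition]\label{lem:decomposition}
Suppose that some $2$-ECSS $O$ of $G$ satisfies $p(V)\ge u(O)+\eta\,c(O)$. Then there is a piece with at most $3L+2$ paid edges and gain at least $\eta$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:local}. They yield the main result of this section.

\begin{lemma}\label{lem:local}
For fixed $C$ and $\eta$, one can find in polynomial time either an inequality that separates $x$, or a $2$-ECSS $H^+$ of $G^+$ with
\[
c(H^+)\le\sum_{e\in E}\Bigl(\frac32-\frac{x_e}4+2\eta\Bigr)c_ex_e .
\]
The encoding length of the inequality is polynomial in that of $(G,c)$, independently of $x$.
\end{lemma}

\begin{proof}
Start with the directed solution that consists of the two virtual arcs from $r$ to each other vertex. Its potential is less than $2nC$. For a set $Y$ of at most $3L+2$ paid edges of $G^+$, let $P_Y$ be the maximal piece that uses only zero-edges and edges of $Y$. It is the component of $r$ after the bridges of this edge set are deleted. While some $P_Y$ has gain at least $\eta$, replace $A$ by $A_{P_Y}$. There are polynomially many sets $Y$, and by Lemma~\ref{lem:exchange} there are at most $2nC/\eta$ iterations.

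Consider the final $A$. A piece whose set of paid edges is $Y$ is contained in $P_Y$. Its gain is at most that of $P_Y$, since $p\ge0$ and $u$ vanishes on zero-edges. Thus no piece with at most $3L+2$ paid edges has gain at least $\eta$. By Lemma~\ref{lem:decomposition}, the inequality
\begin{equation}\label{eq:valid}
\sum_{e\in E}(u_e+\eta c_e)\,z_e\ \ge\ p(V)
\end{equation}
in the variables $z$ is valid for $G$. Its encoding length is as claimed, because each $\beta_e$ is a multiple of $\eta/2$. If $x$ violates~\eqref{eq:valid}, we return this inequality.

Otherwise we return $H^+=H(A)$. Virtual edges contribute nothing to the sum in~\eqref{eq:cost}. For $e\in E$, \eqref{eq:beta} gives $1-2\beta_e\le x_e/2\le(1-\beta_e)x_e$. Hence
\[
c(H^+)\le\sum_{e\in E}(u_e+\eta c_e)x_e+\sum_{e\in E\text{ double}}(1-\beta_e)c_ex_e
=\sum_{e\in E}(1+\beta_e+\eta)c_ex_e ,
\]
and the upper bound on $\beta_e$ in~\eqref{eq:beta} completes the proof.
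\end{proof}

\section{Removing the virtual edges}\label{sec:remove}

In this section the weights lie in $\{0\}\cup[1,W]$. We prove the following strengthening of Theorem~\ref{thm:bounded}.

\begin{theorem}\label{thm:refined}
For fixed $W\ge1$ and $\eps>0$, one can compute in polynomial time a $2$-ECSS $H$ of $G$ and a point $x\in\LP(G)$ such that $c(x)\le\opt$ and
\begin{equation}\label{eq:refined}
c(H)\le\Bigl(\frac32+\eps\Bigr)c(x)-\frac14\sum_{e\in E}c_ex_e^2 .
\end{equation}
\end{theorem}

If the zero-edges form a $2$-ECSS, we return it together with its incidence vector. So assume $\opt>0$. We choose $\eta\le\eps/12$ and set
\[
k=1+1/\eta,\qquad q=k^2W,\qquad C=3W+4(q+kW).
\]

\subsection{Splitting and repairing}\label{subsec:round}

Fix $x\in\LP(G)$. We use the same letter for its restrictions to contractions of $G$.

\begin{definition}[subinstance, portal, firm]
Let $G'$ arise from $G$ by contracting disjoint vertex sets, and call the contracted vertices \textbf{portals}. We say that $G'$ is a \textbf{subinstance} if $G'-z$ is connected for every portal $z$. A $2$-ECSS $H$ of $G'$ is \textbf{firm} if $H-z$ is connected for every portal $z$. The \textbf{penalized weight} of an edge $e$ of $G'$ is
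\[
\hat c_e=c_e+W\cdot(\text{number of ends of $e$ that are portals}).
\]
\end{definition}

The graph $G$ itself is a subinstance without portals. In a subinstance $G'$, a cut is \emph{light} if its $x$-value is at most $k$. The \emph{mass} $\mu(S)$ of a vertex set is the sum of $c_ex_e$ over the edges with both ends in $S$, and $\mu(G')$ is the mass of $V(G')$. The \emph{sides} of a bridge $f$ of a connected spanning subgraph $H_1$ are the vertex sets of the two components of $H_1-f$. The cut of $G'$ between them is the \emph{cut of} $f$.

\begin{algorithm}[ht]
\caption{Rounding a subinstance}\label{alg:round}
\begin{algorithmic}[1]
\Function{Round}{$G'$}
\State Apply Lemma~\ref{lem:local} to $G'$ with weights $\hat c$, the point $x$, and any root.
\If{it returns an inequality} stop the whole recursion and output that inequality.
\EndIf
\State Let $H^+$ be the returned subgraph and $H_0$ its set of non-virtual edges.
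\State Add as few edges of $G'$ as possible to $H_0$ to get a connected spanning subgraph $H_1$.
\If{a bridge of $H_1$ has a light cut and both its sides $S,\bar S$ have mass at least $q$}\label{line:test}
\State \Return $\Round(G'/S)\cup\Round(G'/\bar S)$. \Comment{a \emph{split}}
\EndIf
\State \Return the firm $2$-ECSS given by Lemma~\ref{lem:repair}.
\EndFunction
\end{algorithmic}
\end{algorithm}

Lemma~\ref{lem:local} applies in every call of Algorithm~\ref{alg:round}. Indeed, the penalized weights lie in $\{0\}\cup[1,\infty)$, and the optimum stays positive because every edge at a portal is paid. The next two lemmas are proved in Appendix~\ref{app:remove}.

\begin{lemma}\label{lem:combine}
Let $S$ and $\bar S$ be nonempty and induce connected subgraphs of a subinstance $G'$. Then $G'/S$ and $G'/\bar S$ are subinstances. The union of a firm $2$-ECSS of $G'/S$ and a firm $2$-ECSS of $G'/\bar S$ is a firm $2$-ECSS of $G'$.
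\end{lemma}

\begin{lemma}\label{lem:repair}
If the test in line~\ref{line:test} fails, then one can find in polynomial time a firm $2$-ECSS $H$ of $G'$ with $c(H)\le\hat c(H^+)+2\eta\,\mu(G')$. Here virtual edges have weight $C$.
\end{lemma}

\begin{lemma}\label{lem:round}
$\Round(G)$ runs in polynomial time. It outputs either an inequality that separates $x$, of encoding length polynomial in that of $(G,c)$, or a $2$-ECSS $H$ of $G$ that satisfies~\eqref{eq:refined}.
\end{lemma}

\begin{proof}
Consider any moment after $s\ge1$ splits, and the $s+1$ leaves of the current recursion tree. Each of them has mass at least $q$. A split duplicates only the edges of a light cut, so it raises the total mass of the leaves by at most $kW$. Therefore $sq\le c(x)+skW$. Since $q-kW=kW/\eta$, we get
\begin{equation}\label{eq:splits}
skW\le\eta\,c(x),
\end{equation}
which also holds for $s=0$. In particular $s\le|E|$, so the running time is polynomial. An inequality found in a subinstance is valid for $G$, and thus separates $x$.

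Suppose that no inequality is found, and let $s$ be the final number of splits. By Lemmas~\ref{lem:combine} and~\ref{lem:repair}, the output $H$ is a $2$-ECSS of $G$. Put $\lambda_e=\frac32-\frac{x_e}4+2\eta\le2$ and $B(G')=\sum_{e\in E(G')}\lambda_e\hat c_ex_e$. By Lemmas~\ref{lem:local} and~\ref{lem:repair}, a leaf $G'$ contributes at most $B(G')+2\eta\,\mu(G')$ to $c(H)$.

A split replaces each edge $e$ of the cut by two copies, which together have two more portal ends than $e$ had. So the total penalized weight of $e$ grows by $c_e+2W\le3W$, while other edges are unaffected. Hence a split raises the sum of $B$ over the leaves by at most $6kW$. With~\eqref{eq:splits} we obtain
\[
c(H)\le\sum_{e\in E}\lambda_ec_ex_e+6skW+2\eta\bigl(c(x)+skW\bigr)
\le\Bigl(\frac32+12\eta\Bigr)c(x)-\frac14\sum_{e\in E}c_ex_e^2 .\qedhere
\]
\end{proof}

\subsection{Finding a point that can be rounded}\label{subsec:ellipsoid}

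\begin{proof}[Proof of Theorem~\ref{thm:refined}]
Let $N$ be the product of the denominators of the weights, so that $\opt$ is a multiple of $1/N$. We answer a query $x\in\mathbb{Q}^E$ as follows.
\begin{itemize}
\item[(i)] If $x\notin\LP(G)$, answer with a violated constraint of the Cut LP, found by checking the bounds and computing a minimum cut.
\item[(ii)] Otherwise run $\Round(G)$. If it outputs an inequality, answer with that inequality.
\item[(iii)] If it outputs a $2$-ECSS $H$, record the pair $(H,x)$. Answer with $c(z)\le g$, where $g$ is the largest multiple of $1/N$ that is strictly smaller than $c(x)$.
\end{itemize}
This procedure meets the hypotheses of Fact~\ref{fact:ellipsoid}, so in polynomial time we obtain answers without a common solution. The incidence vector of an optimal $2$-ECSS satisfies all answers of types (i) and (ii). It therefore violates an answer of type (iii). For that query we have $\opt>g$, and so $\opt\ge g+1/N\ge c(x)$. We return a recorded pair with the smallest $c(x)$. It satisfies~\eqref{eq:refined} by Lemma~\ref{lem:round}.
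\end{proof}

\section{Algorithm for spread-out solutions}\label{sec:spread}

Now let $G$ be a \texttt{MAP} instance with zero-edge matching $M$, and let $m=n-|M|$ be the number of components of $(V,M)$. Every $2$-ECSS has at least $n$ edges, so
\begin{equation}\label{eq:m}
n/2\le m\le\opt .
\end{equation}
For $x\in\LP(G)$, put $Q(x)=\sum_{e\in E\setminus M}x_e^2$. Theorem~\ref{thm:refined} beats $3/2$ unless $Q(x)$ is very small, and this section handles that case. The three lemmas below are proved in Appendix~\ref{app:spread}. The first is standard; compare the preprocessing in~\cite{CCDZ21,GHM23}.

\begin{lemma}\label{lem:simple}
\begin{itemize}
\item[(i)] Suppose that a multiset of edges of $G$ forms a $2$-edge-connected graph on $V$, and count each repeated copy of an edge with weight $1$. Then a $2$-ECSS of $G$ of no larger weight can be found in polynomial time.
\item[(ii)] An $\alpha$-approximation for \texttt{MAP} on simple graphs yields an $\alpha$-approximation for \texttt{MAP}.
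\end{itemize}
\end{lemma}

For the rest of this section, $G$ is simple.

\begin{definition}[path cover]
A \textbf{path cover} is an edge set $F\supseteq M$ such that every component of $(V,F)$ is a path, possibly with a single vertex.
\end{definition}

A path cover with $t$ unit-edges has $m-t$ paths. We first find one with many unit-edges, and then complete it.

\begin{lemma}\label{lem:pathcover}
For fixed $\gamma\in(0,\frac23)$, one can find in polynomial time a path cover with at least $(\frac23-\gamma)(2m-\opt-1)$ unit-edges.
\end{lemma}

\begin{lemma}\label{lem:complete}
Given a path cover with $t$ unit-edges, one can find in polynomial time a $2$-ECSS $H'$ such that, for every $x\in\LP(G)$,
\[
c(H')\le 2m-t-1+\sqrt{24\,n\,Q(x)} .
\]
\end{lemma}

The term $2m-t=t+2(m-t)$ pays for the path cover and for one edge at each path end. More edges are needed only if many vertices have small neighborhoods. At such vertices, $x$ cannot be spread out.

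\begin{theorem}\label{thm:spread}
For a \texttt{MAP} instance on a simple graph, one can find in polynomial time a $2$-ECSS $H'$ such that, for every $x\in\LP(G)$,
\[
c(H')\le\Bigl(\frac43+\frac1{200}\Bigr)\opt+\sqrt{48\,\opt\cdot Q(x)} .
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:pathcover} with $\gamma=\frac1{200}$, and then Lemma~\ref{lem:complete}. By~\eqref{eq:m} we have $n\le2\,\opt$ and
\[
2m-t-1\le\Bigl(\frac23+2\gamma\Bigr)m+\Bigl(\frac23-\gamma\Bigr)\opt\le\Bigl(\frac43+\gamma\Bigr)\opt .\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
The subgraph $H$ of Theorem~\ref{thm:refined} satisfies $c(H)\le(\frac32+\eps)c(x)\le(\frac32+\eps)\opt$. \texttt{FAP} is the case $W=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:map}]
By Lemma~\ref{lem:simple}(ii), we may assume that $G$ is simple. Compute $H$ and $x$ by Theorem~\ref{thm:refined} with $W=1$ and $\eps=1/50000$. Compute $H'$ by Theorem~\ref{thm:spread}, and output the lighter of $H$ and $H'$. If $Q(x)\ge\opt/2000$, then
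\[
c(H)\le\Bigl(\frac32+\frac1{50000}-\frac1{8000}\Bigr)\opt=1.499895\cdot\opt .
\]
Otherwise,
\[
c(H')\le\Bigl(\frac43+\frac1{200}+\sqrt{\frac{48}{2000}}\Bigr)\opt\le1.494\cdot\opt .\qedhere
\]
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We obtained the ratio $1.4999$ for \texttt{MAP}, and $3/2+\eps$ for \texttt{FAP} and for all instances whose positive weights have bounded ratio. Two natural targets remain out of reach.

The first is the ratio $4/3$ for \texttt{MAP}, which would match the known lower bound on the integrality gap of the Cut LP~\cite{BDS22}. Our second algorithm approaches it when $Q(x)/\opt$ is small. The bottleneck is the square-root term in Lemma~\ref{lem:complete}, which arises because the path cover is chosen without regard to the cost of completing it.

The second is the ratio $3/2+\eps$ for arbitrary weights. The local search needs no upper bound on the weights. The bound $W$ enters only when we pay for splits and repairs, and through them it enters the price $C$ and the running time.

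\section*{Appendix}
\appendix

\section{Local search (proofs of Lemmas~\ref{lem:exchange} and~\ref{lem:decomposition})}\label{app:local}

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
Let $S\subseteq V\setminus\{r\}$ be nonempty. If $S$ contains a vertex of $P$, then two edges of $P$ cross $S$, because $P$ is $2$-edge-connected and contains $r$. Their arcs into $S$ belong to $A_P$. If $S$ contains no vertex of $P$, then no arc entering $S$ was deleted. So $A_P$ is a directed solution.

We compare the potentials edge by edge. Let $\pi_e$ be the total share of those arcs of $e$ that lie in $A$ and have their head in $V(P)$. Then $\sum_e\pi_e=p(V(P))$.

Let $e\notin P$. Deleting the arc of a single edge lowers its term in $\Phi$ by $c_e$. Deleting one arc of a double edge lowers it by $\beta_ec_e$, and deleting both lowers it by $(1+\beta_e)c_e\ge2\beta_ec_e$. In every case the term falls by at least $\pi_e$.

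Let $e\in P$. Both ends of $e$ lie in $V(P)$, and $e$ becomes double. Its term rises by $(1+\beta_e)c_e$, $\beta_ec_e$ or $0$, according as $e$ was unused, single or double. In every case this equals $u_e-\pi_e$. Summing over all edges proves the lemma.
\end{proof}

For the decomposition lemma we need a uniform cycle cover. Two parallel edges count as a cycle.

\begin{fact}[Bermond, Jackson and Jaeger~\cite{BJJ83}]\label{fact:cycles}
Every $2$-edge-connected graph has a list of cycles, possibly with repetitions, in which each edge occurs exactly four times.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:decomposition}]
Put $w_e=u_e+\eta c_e\ge0$, so that $p(V)\ge w(O)$. For a subgraph $K$ of $O$, let
\[
\sigma(K)=p(V(K))-w(K).
\]
Call $K$ a \emph{cluster} if it is $2$-edge-connected, has fewer than $L$ paid edges, and satisfies $\sigma(K)\ge0$. Single vertices are clusters. Choose clusters $K_1,\dots,K_h$ whose vertex sets partition $V$, with $h$ as small as possible.

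If $h=1$, then $K_1$ is a $2$-ECSS of $G$, and hence a piece. It has a paid edge because $\opt>0$. So $\gain(K_1)=\sigma(K_1)+\eta\,c(K_1)\ge\eta$, and we are done. Assume from now on that $h\ge2$.

\paragraph*{A cycle that pays for itself.}
Let $O'$ arise from $O$ by contracting each $V(K_i)$. This graph is $2$-edge-connected, and
\[
w(O')\le w(O)-\sum_{i}w(K_i)\le p(V)-\sum_iw(K_i)=\sum_i\sigma(K_i).
\]
Apply Fact~\ref{fact:cycles} to $O'$. A vertex of degree $d$ lies on $2d\ge4$ cycles of the list. For each cycle, take the sum of $\sigma$ over its vertices minus the sum of $w$ over its edges. Since $\sigma(K_i)\ge0$ for all $i$, these numbers add up to at least $4\sum_i\sigma(K_i)-4w(O')\ge0$. So one of them is nonnegative. After renumbering, $O'$ has a cycle $K_1,e_1,K_2,\dots,K_\ell,e_\ell$ with $\ell\ge2$ and
\begin{equation}\label{eq:cycle}
\sum_{i=1}^{\ell}\bigl(\sigma(K_i)-w_{e_i}\bigr)\ge0 .
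\end{equation}
The union of these clusters and edges is a $2$-edge-connected subgraph of $O$ with $\sigma\ge0$. By the minimality of $h$ it is not a cluster. Hence it has at least $L$ paid edges.

\paragraph*{A segment that pays for itself.}
Each pair $(K_i,e_i)$ has at most $L$ paid edges. Scan the pairs in order, and close a group as soon as it has at least $L$ paid edges. Append any leftover pairs to the last group. Every group then has between $L$ and $3L$ paid edges. By~\eqref{eq:cycle}, some group $(K_a,e_a),\dots,(K_b,e_b)$ has a nonnegative sum. Let $X$ be the set of its edges, including $e_b$, and let $Z=V(K_a)\cup\dots\cup V(K_b)$. Then
\[
p(Z)\ge w(X)=u(X)+\eta\,c(X)\ge u(X)+\eta L .
\]

Take $K_a,\dots,K_b$ together with $e_a,\dots,e_{b-1}$. Join a new vertex by one edge to a vertex of $K_a$ and by another edge to a vertex of $K_b$. This graph is $2$-edge-connected. It remains so when we identify the new vertex with $r$ and delete loops. The at most two remaining new edges can be taken to be distinct virtual edges, so we have a piece $P$.

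The piece $P$ has at most $3L+2$ paid edges, and $Z\subseteq V(P)$. Every virtual edge has $u_e\le\frac32C$, so $u(P)\le u(X)+3C$. Therefore $\gain(P)\ge\eta L-3C\ge\eta$.
\end{proof}

\section{Splitting and repairing (proofs of Lemmas~\ref{lem:combine} and~\ref{lem:repair})}\label{app:remove}

\begin{proof}[Proof of Lemma~\ref{lem:combine}]
Deleting the new portal from $G'/\bar S$ leaves $G'[S]$, which is connected. Deleting an old portal $z\in S$ leaves $(G'-z)/\bar S$, which is connected too. So $G'/\bar S$ is a subinstance, and by symmetry so is $G'/S$.

Let $H_a$ and $H_b$ be firm $2$-ECSSs of $G'/\bar S$ and $G'/S$, respectively, and let $H=H_a\cup H_b$. Firmness at the new portals shows that $H[S]$ and $H[\bar S]$ are connected. Let $y$ be an edge or a portal of $G'$. By symmetry, we may assume that $y$ does not belong to $G'[\bar S]$. Then $\bar S$ induces a connected subgraph of $H-y$. Moreover, $(H-y)/\bar S$ contains the connected spanning subgraph $H_a-y$. Hence $H-y$ is connected.
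\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Let $\tau$ be the number of virtual edges in $H^+$, so that $\hat c(H^+)=\hat c(H_0)+C\tau$. Since $H^+$ is connected, $H_1$ has at most $\tau$ edges outside $H_0$. They weigh at most $W\tau$ in total.

\paragraph*{The small sides.}
Call a side of a bridge of $H_1$ \emph{small} if the cut of the bridge is light and the side has mass less than $q$. As the test failed, every bridge with a light cut has a small side. Let $U$ be the union of all small sides. We claim that $U$ is a union of at most $2\tau$ of them.

Each side of a bridge is crossed by at most one edge of $H_0$, and hence by a virtual edge of $H^+$. In particular, if $\tau=0$ then there are no bridges and $U=\emptyset$. Let $\tau\ge1$. Any two sides of bridges of a connected graph are nested, are disjoint, or together contain all vertices. If two small sides contain all vertices, the claim holds. Otherwise the maximal small sides are pairwise disjoint. A virtual edge crosses at most two of them, so there are at most $2\tau$. This proves the claim.

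The edges with an end in a given small side have total $c_ex_e$ at most $q+kW$. So the edges with an end in $U$ have total $c_ex_e$ at most $2\tau(q+kW)$.

\paragraph*{Covering the bridges.}
For the edges of $G'$, define
\[
y_e=\begin{cases}
1&\text{if }e\in H_1,\\
x_e&\text{if $e\notin H_1$ has an end in }U,\\
\eta x_e&\text{otherwise.}
\end{cases}
\]
We check that $y\in\LP(G')$. A cut with two or more edges of $H_1$ has $y$-value at least $2$. Any other cut $\delta(S)$ contains exactly one edge $f$ of $H_1$, and it is the cut of the bridge $f$. If this cut is not light, then $y(\delta(S)\setminus\{f\})\ge\eta(k-1)=1$. If it is light, then all its edges have an end in $U$, so $y(\delta(S)\setminus\{f\})=x(\delta(S)\setminus\{f\})\ge1$.

Apply Fact~\ref{fact:jain} with weight $0$ on $H_1$ and weight $c$ elsewhere. This extends $H_1$ to a $2$-ECSS $H_2$ of $G'$ at an additional weight of at most $2\eta\,\mu(G')+4\tau(q+kW)$.

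\paragraph*{Making the solution firm.}
For a portal $z$, the graph $H_1-z$ has at most $\deg_{H_1}(z)$ components, and therefore so does $H_2-z$. Since $G'-z$ is connected, fewer than $\deg_{H_1}(z)$ further edges make $H_2-z$ connected. Adding these edges for all portals gives a firm $2$-ECSS $H$. The added weight is at most
\[
W\sum_z\deg_{H_1}(z)\le W\sum_z\deg_{H_0}(z)+2W\tau=\hat c(H_0)-c(H_0)+2W\tau .
\]
Altogether,
\[
c(H)\le\hat c(H_0)+3W\tau+4\tau(q+kW)+2\eta\,\mu(G')=\hat c(H^+)+2\eta\,\mu(G').\qedhere
\]
\end{proof}

\section{Path covers and their completion (proofs of Lemmas~\ref{lem:simple}--\ref{lem:complete})}\label{app:spread}

\subsection{Parallel edges}

\begin{proof}[Proof of Lemma~\ref{lem:simple}]
(i) Delete a repeated copy of an edge $e$. Every cut that loses an edge still contains a copy of $e$, so only that copy can become a bridge. If it does, add another edge of $G$ from its cut. Such an edge exists, is not yet in use, and has weight at most $1$. The weight has not increased, and there is one repetition fewer. Repeat until none is left.

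(ii) An edge set is a $2$-ECSS of $G$ if and only if it restricts to a $2$-ECSS of every block, that is, of every maximal connected subgraph without a cut vertex. So we treat the blocks separately. In a block with two vertices, take the two lightest edges. In a larger block, keep one lightest edge of each parallel class. The resulting simple graph is $2$-vertex-connected, and hence $2$-edge-connected.

Take an optimal solution of the block and replace each of its edges by the edge kept from the same class. A class contains at most one zero-edge, so the weight does not increase when repeated copies are counted with weight $1$. By (i), the simple graph has the same optimum as the block.
\end{proof}

\subsection{Finding a path cover}

\begin{fact}[Lee, Sviridenko and Vondr\'ak~\cite{LSV13}]\label{fact:parity}
Consider a matroid, given by an independence oracle, and a collection of disjoint $3$-element subsets of its ground set. The task is to select as many of these triples as possible so that their union is independent. For each fixed $\gamma>0$, a selection of at least $\frac23-\gamma$ times the maximum size can be found in polynomial time.
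\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:pathcover}]
Let $T$ be a set of unit-edges. Then $M\cup T$ is a path cover if and only if each vertex $v$ meets at most $2-\deg_M(v)$ edges of $T$, and $T$ is a forest after the edges of $M$ are contracted. Represent a unit-edge $e=vw$ by the triple $\{(e,v),(e,w),e\}$. The first condition is a partition matroid on the pairs, and the second is a graphic matroid on the edges. We apply Fact~\ref{fact:parity} to their direct sum. It remains to show that some path cover has at least $2m-\opt-1$ unit-edges.

Let $O\supseteq M$ be an optimal $2$-ECSS. Run a depth-first search in $O$ that, on reaching a vertex, first follows its edge of $M$ if the other end is unvisited. The search tree contains $M$. The number of non-tree edges is $\opt+|M|-(n-1)=\opt-m+1$. Every childless vertex is the lower end of a non-tree edge, so there are at most $\opt-m+1$ childless vertices.

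At each vertex that has children, keep the edge to just one child, choosing the edge of $M$ if it leads to a child. The kept edges form a path cover with one path for each childless vertex. It has at least $m-(\opt-m+1)$ unit-edges.
\end{proof}

\subsection{Completing a path cover}

We use the unit-cost case of Frank's theorem on covering an intersecting supermodular function by arcs. A family of sets is \emph{laminar} if any two members are disjoint or nested.

\begin{fact}[Frank~\cite{Frank79}; see also {\cite[Chapter~60]{Sch03}}]\label{fact:frank}
Let $D$ be a digraph and $F$ a set of undirected edges, both on $V$, and let $r\in V$. For nonempty $S\subseteq V\setminus\{r\}$, put $g(S)=2-|F\cap\delta(S)|$. Assume that an arc of $D$ enters every $S$ with $g(S)>0$. Then the minimum size of a multiset of arcs that enters each $S$ at least $g(S)$ times equals
\[
\max_{\cF}\ \sum_{S\in\cF}g(S).
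\]
The maximum is over laminar families $\cF$ of sets with $g(S)>0$ such that no arc of $D$ enters two members. A minimum multiset can be found in polynomial time.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
Let $F$ be the path cover, and let $r$ be an end of one of its paths. Let $D$ consist of both arcs of every unit-edge, including the unit-edges of $F$. A set with $g(S)>0$ is crossed by at most one zero-edge, and hence by a unit-edge. So Fact~\ref{fact:frank} applies.

Let $B$ be a minimum multiset of arcs, and let $\cF$ be a family that attains the maximum. The edges of $F$, together with one edge for each arc of $B$, cross every cut at least twice. Lemma~\ref{lem:simple}(i) turns them into a $2$-ECSS $H'$ with
\begin{equation}\label{eq:dual}
c(H')\le t+|B|=t+\sum_{S\in\cF}g(S).
\end{equation}

\paragraph*{Minimal members.}
The edges of $F$ inside a nonempty set $S$ form a forest, so there are at most $|S|-1$ of them. Hence
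\[
\sum_{v\in S}\bigl(2-\deg_F(v)\bigr)\ge2|S|-2(|S|-1)-|F\cap\delta(S)|=g(S).
\]
The terms $2-\deg_F(v)$ are nonnegative and sum to $2(m-t)$ over $V$, and the term of $r$ is at least $1$. The minimal members of $\cF$ are disjoint and avoid $r$, so they contribute at most $2(m-t)-1$ to the sum in~\eqref{eq:dual}. Let $b$ be the number of non-minimal members. Each contributes at most $2$, and therefore
\begin{equation}\label{eq:b}
c(H')\le2m-t-1+2b .
\end{equation}
It remains to show that $b^2\le6n\,Q(x)$ for every $x\in\LP(G)$. We may assume $b\ge1$.

\paragraph*{Non-minimal members.}
The \emph{children} of $S\in\cF$ are the maximal members properly contained in $S$. Let $S^\circ$ be the set of vertices of $S$ that lie in no child of $S$. The sets $S^\circ$ are pairwise disjoint. They are also nonempty: some arc enters $S$, and its head cannot lie in a child, since the arc would then enter two members.

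For each non-minimal member $S$, choose a child $T_S$ and a vertex $v_S\in T_S^\circ$. The vertices $v_S$ are distinct. Let $d_S$ be the number of unit-edges at $v_S$.

Consider a unit-edge $v_Sw$. We have $w\in S$, as otherwise the arc from $w$ to $v_S$ would enter both $T_S$ and $S$. Among the members properly contained in $S$, only $T_S$ contains $v_S$. The arc from $v_S$ to $w$ enters at most one member. So, apart from $T_S$, at most one member properly contained in $S$ contains $w$. It follows that $w\in X^\circ$, where $X$ is $S$, a child of $S$, or a child of $T_S$.

A fixed member $X$ arises in this way for at most three sets $S$, namely $X$ itself, its parent and its grandparent. Since $G$ is simple, we conclude that
\[
\sum_Sd_S\le3\sum_{X\in\cF}|X^\circ|\le3n ,
\]
where the first sum is over the $b$ non-minimal members.

Now let $x\in\LP(G)$. Each vertex meets at most one zero-edge, so the unit-edges at $v_S$ have total $x$-value at least $1$. By the Cauchy--Schwarz inequality, their squared values sum to at least $1/d_S$. Each edge has two ends, so a second application of Cauchy--Schwarz gives
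\[
2\,Q(x)\ge\sum_S\frac1{d_S}\ge\frac{b^2}{\sum_Sd_S}\ge\frac{b^2}{3n}.
\]
Thus $2b\le\sqrt{24\,n\,Q(x)}$, and the lemma follows from~\eqref{eq:b}.
\end{proof}

\end{document}
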